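# Electroweak monopoles of arbitrary charge: existence, stability and phase diagram

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the static Weinberg–Salam energy around a point magnetic charge $n$, with no symmetry assumption. We show that the renormalized energy attains its minimum for every $n\ge2$ and all couplings. The minimizer is a smooth non-Abelian solution, and it is not spherically symmetric if $n\geq3$. This proves the conjecture of Gervalle and Volkov that the unstable Dirac monopoles have stable non-Abelian counterparts in every charge. We then show that the minimum is equivalent to a constant times $n^{3/2}$. The constant is explicit if $M_H\le M_Z$, and we determine it within $2.4\%$ for the physical masses. For $M_H>M_Z$ and large $n$, minimizers have no continuous symmetry. They consist of a round bubble of unbroken phase, a mixed corona and the ordinary vacuum, and we find the two radii that separate these regions.

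## 1. Introduction

The bosonic sector of the electroweak theory describes a $U(2)$ connection $A$ on a Hermitian bundle $E$ of rank two, together with a section $\Phi$ of $E$, the Higgs field. We call $(A,\Phi)$ a *state*. In a local gauge,
$$D=\nabla-\tfrac i2\,(y+a\cdot\sigma),$$
where $\sigma$ denotes the Pauli matrices. The magnetic field is $\mathcal B=\frac12(Y+W\cdot\sigma)$. Here $Y=\operatorname{curl}y$ is the hypercharge field and $W$ is the $SU(2)$ field.

We take $1/M_W$ as unit of length. The parameters are
$$m=M_H/M_W>0,\qquad z=M_Z/M_W>1,\qquad \gamma=\cot^2\theta_W=\frac1{z^2-1},$$
and the energy density is proportional to $|W|^2+\gamma|Y|^2+4|D\Phi|^2+m^2(1-|\Phi|^2)^2$.

A monopole of charge $n$ is a state on $\mathbb R^3\setminus\{0\}$ whose bundle has degree $n$ on the spheres $S_r=\{|x|=r\}$. Complex conjugation reverses the charge, so we take $n>0$. We put $\nu=n/2$ and $Y_0=\nu x/|x|^3$. The fields $Y$ and $Y_0$ have the same flux, $2\pi n$.

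The point charge has an infinite Coulomb energy, independent of the state, which we subtract. Write $\langle\cdot\rangle_r$ for the mean over $S_r$. Let $\epsilon_n=0$ for even $n$ and $\epsilon_n=1$ for odd $n$. The functional is
$$\mathcal E(A,\Phi)=4\pi\int_0^\infty g(r)\,r^2dr,$$
$$g(r)=\Big\langle |W|^2+\gamma|Y-Y_0|^2+4|D\Phi|^2+m^2(1-|\Phi|^2)^2\Big\rangle_r-\frac{\epsilon_n}{4r^4}.\tag{1.1}$$
Its infimum in charge $n$ is denoted by $\mathcal E_n$.

For $n=1$ the Dirac monopole has energy zero. For $n\ge2$ it is unstable. Gervalle and Volkov [GV1] conjectured that the Cho–Maison monopole, which has $n=2$, is the first of a sequence of stable non-Abelian monopoles, one for each charge, the others not being rotationally invariant.

*Sections 2 and 3 deal with a fixed charge.* In Section 2 we construct states of finite energy and minimize. In Section 3 we restrict the functional to a sphere and apply the Bochner–Kodaira–Nakano formula. This proves the conjecture, with stability in the form of absolute minimality.

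**Theorem 1.1.** *Let $m>0$, $z>1$ and $n\ge2$. Then $\mathcal E_n$ is finite and attained. Every minimizer is, in a suitable gauge, a smooth solution of the Weinberg–Salam equations on $\mathbb R^3\setminus\{0\}$ with $|\Phi|\le1$. Its second variation is nonnegative on all compactly supported perturbations, and its connection is irreducible. If $n\ge3$, it is not spherically symmetric.*

*Sections 4 and 5 deal with large charges.* In Section 4 we introduce a reduced problem in the plane. In Section 5.1 we show that it governs $\mathcal E_n$. For $\mu>1$ put
$$C(\mu)=\frac{32\pi}{3}\,\frac{\sqrt{m\mu}}{1+\mu}.$$

**Theorem 1.2.** *The limit $C_*=\lim_{n\to\infty}\nu^{-3/2}\mathcal E_n$ exists. If $m\le z$, then $C_*=C(z)$. If $m>z$, then $C(m)\le C_*<C(z)$.*

The physical values $\sin^2\theta_W=0.23$ and $M_H^2/M_Z^2=1.88$ give $20.43<C_*<20.90$. The strict inequality in Theorem 1.2 has a geometric consequence.

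**Theorem 1.3.** *Any sequence of smooth axially symmetric states of charge $n\to\infty$ satisfies $\liminf\nu^{-3/2}\mathcal E\ge C(z)$. If $m>z$ and $n$ is large enough, a minimizer is therefore invariant, up to gauge, under only finitely many rotations.*

In particular, at large charge the axially symmetric multi-monopoles computed in [GV2] cannot be the ground states.

Section 5.2 describes the minimizers. Choose one in each charge, and set
$$P_n(s)=\langle|\Phi_n|^2\rangle_{s\sqrt\nu},\qquad N_n(s)=\langle|\Phi_n|^2(1-|\Phi_n|^2)\rangle_{s\sqrt\nu}.$$

**Theorem 1.4.** *The following limits hold in $L^1_{loc}$ as $n\to\infty$.*

*(a) Suppose $m>z$. Then $P_n\to0$ on $(0,1/m)$ and $P_n\to1$ on $(1,\infty)$. Moreover $\liminf\int_IN_n>0$ for every nonempty open interval $I\subset(1/m,1)$.*

*(b) Suppose $m\le z$. Then $P_n$ tends to the function $\dfrac{mz-s^{-2}}{mz-m/z}$, truncated to $[0,1]$. If $m<z$, then also $N_n\to0$ on $(0,\infty)$.*

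In the variable $s=|x|/\sqrt\nu$, the phase diagram is thus:

| | $S$ | $M$ | $V$ |
|---|---|---|---|
| $M_H\ge M_Z$ | $s<1/m$ | $1/m<s<1$ | $s>1$ |
| $M_H\le M_Z$ | $s<1/\sqrt{mz}$ | $1/\sqrt{mz}<s<\sqrt{z/m}$ | $s>\sqrt{z/m}$ |

where

- $S$ is the bubble in which $\Phi$ vanishes asymptotically and the electroweak symmetry is restored;
- $M$ is the corona, which for $M_H<M_Z$ is a mixture of regions with $|\Phi|\approx0$ and $|\Phi|\approx1$;
- $V$ is the ordinary vacuum, where $|\Phi|\to1$.

## 2. General study of the functional

### 2.1 Functional setting

We take $A$ and $\Phi$ of class $H^1_{loc}$ on $\mathbb R^3\setminus\{0\}$, and gauge transformations of class $H^2_{loc}$. The flux of $Y$ is fixed, so
$$\langle|Y-Y_0|^2\rangle_r=\langle|Y|^2\rangle_r-\nu^2/r^4 .$$
The subtractions in (1.1) therefore affect neither the field equations nor the second variation. For even $n$, $\mathcal E$ is a constant multiple of the regularized energy of [GV2]. For odd $n$, the extra term is explained by the following case of the Atiyah–Bott bound [AB].

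**Lemma 2.1.** *For almost every $r$ we have $\langle|W|^2\rangle_r\ge\epsilon_n/(4r^4)$. In particular $g\ge0$.*

*Proof.* Let $n$ be odd. The curvature depends continuously in $L^2_{loc}$ on $A\in H^1_{loc}$, so we may assume that $A$ is smooth. It defines a holomorphic structure on $E|_{S_r}$. By Grothendieck's splitting theorem there is a holomorphic line subbundle of degree at least $(n+1)/2$. Curvature decreases in holomorphic subbundles [GH], so
$$\pi(n+1)\le\tfrac12\int_{S_r}\Big(Y\cdot\frac xr+|W|\Big)=\pi n+\tfrac12\int_{S_r}|W|.$$
The Cauchy–Schwarz inequality gives the result. **QED**

### 2.2 The two homogeneous states and their junction

Let $L^d$ be the line bundle of degree $d$ on $S^2$ with its connection of constant curvature, pulled back to $\mathbb R^3\setminus\{0\}$.

- The *symmetric state* is $E=L^{\lfloor\nu\rfloor}\oplus L^{\lceil\nu\rceil}$ with $\Phi=0$. We write $A_S$ for its connection. It has $g=m^2$.
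- The *Dirac state* is $E=L^0\oplus L^n$ with $\Phi=(1,0)$. It has $g=(\nu^2-\epsilon_n/4)r^{-4}$.

For $n\ge2$ the energy of the first diverges at infinity, and that of the second diverges at the origin. They can be joined at a bounded cost per unit area.

**Proposition 2.2.** *Let $n\ge2$ and $R\ge\sqrt\nu$. There is a smooth state equal to the symmetric state for $r\le R$ and gauge equivalent to the Dirac state for $r\ge R+1$. On $[R,R+1]$ it satisfies $g\le C$, where $C$ depends only on $m$.*

*Proof.*

**Step 1.** *The bundle $L^{\lfloor\nu\rfloor}\oplus L^{\lceil\nu\rceil}$ over $S^2$ has a unit section $v$ with $|Dv|\le C\sqrt n$.*

Away from the poles, $L^d$ has potential $\frac d2(1-\cos\theta)\,d\varphi$, so
$$|De^{ij\varphi}|=\frac{|j-\frac d2(1-\cos\theta)|}{\sin\theta}.\tag{2.1}$$
The section $e^{ij\varphi}$ extends smoothly to the north pole if $j=0$, and to the south pole if $j=d$.

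Let $N=\lceil\sqrt n\rceil$ and $\theta_k=k\pi/N$ for $0\le k\le N$. Choose smooth functions $\chi_k(\theta)\geq0$, supported in $|\theta-\theta_k|\le3\pi/(4N)$, with $\sum\chi_k^2=1$ and $|\chi_k'|\le CN$. Assign the even indices to the first summand and the odd indices to the second. Let $d_k$ be the degree of the summand assigned to $k$, and let $j_k$ be an integer nearest to $\frac{d_k}2(1-\cos\theta_k)$.

Define $v$ as the sum of the sections $\chi_ke^{ij_k\varphi}$, each placed in its summand. Indices of the same parity give disjoint supports, so $|v|=1$.

For $0<k<N$, on the support of $\chi_k$ we have $\sin\theta\ge c/N$ and $|\cos\theta-\cos\theta_k|\le C\sin\theta/N$. There (2.1) is at most $CN+Cn/N$. For $k=0$ it equals $\frac{d_0}2\tan\frac\theta2\le Cn/N$, and $k=N$ is the same. This proves the claim.

**Step 2.** Pull $v$ back radially. There is a unique $\mathfrak{su}(E)$-valued one-form $\alpha$ with $\alpha v=-Dv$, and $|\alpha|\le C\sqrt n/r$. The connection $A_D=A_S+\alpha$ makes $v$ parallel and has the same determinant connection as $A_S$. Hence $(A_D,v)$ is the Dirac state.

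Let $\tau(r)$ increase smoothly from $0$ to $1$ on $[R,R+1]$. The state $(A_S+\tau\alpha,\tau v)$ has $Y=Y_0$ and curvature
$$(1-\tau)F_{A_S}+\tau F_{A_D}+(\tau^2-\tau)\,\alpha\wedge\alpha+\tau'\,dr\wedge\alpha .$$
For $r\ge\sqrt\nu$, this curvature and the covariant derivative of $\tau v$ are bounded by an absolute constant. **QED**

### 2.3 Existence and regularity of minimizing states

We use Uhlenbeck's compactness theorem [Uh] in the following form [We, Theorem A′]. Suppose that a three-manifold is exhausted by compact submanifolds $M_k$ that are deformation retracts of it. Consider a sequence of $H^1_{loc}$ connections on a fixed bundle with compact structure group, whose curvatures are bounded in each $L^2(M_k)$. After $H^2_{loc}$ gauge transformations, a subsequence converges weakly in each $H^1(M_k)$ to a connection on the same bundle.

**Theorem 2.3.** *For $n\geq2$, $\mathcal E_n$ is finite and attained. Every minimizer is gauge equivalent to a smooth solution of the field equations and has nonnegative second variation. The function $\rho=|\Phi|^2$ satisfies $\rho\le1$ and*
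$$\Delta\rho=2|D\Phi|^2-m^2\rho(1-\rho).\tag{2.2}$$

*Proof.*

**Step 1.** Proposition 2.2 gives $\mathcal E_n<\infty$. Take a minimizing sequence. Since $g\ge0$, on each shell $M_k=\{1/k\le|x|\le k\}$ the curvatures and covariant derivatives are bounded in $L^2$, and the Higgs fields are bounded in $L^4$.

After changing gauge and extracting a subsequence, the connections converge weakly in $H^1_{loc}$. The Higgs fields are then bounded in $H^1_{loc}$, and we may assume that they converge weakly too. Both convergences are strong in $L^4_{loc}$. Thus the curvatures and covariant derivatives converge weakly in $L^2_{loc}$.

It follows that the limit satisfies $4\pi\int_{1/k}^kg\,r^2dr\le\mathcal E_n$ for every $k$. It lives on the same bundle, so it has charge $n$. By monotone convergence it is a minimizer.

**Step 2.** A minimizer is a weak solution with nonnegative second variation. In a local Coulomb gauge [Uh], the pair $w=(A,\Phi)$ solves a semilinear elliptic system with
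$$|\Delta w|\le C\big(|w||\nabla w|+|w|^3+|w|\big).$$
The right side lies in $L^{3/2}_{loc}$. Hence $\nabla w\in L^3_{loc}$ and $w\in L^p_{loc}$ for all finite $p$. The right side is then in $L^2_{loc}$, and the usual iteration gives smoothness (see [JT]). The transition functions between these gauges are smooth, so the state is smooth.

Replacing $\Phi$ by $\Phi/\max(1,|\Phi|)$ does not increase $|D\Phi|$, and it lowers the potential wherever $|\Phi|>1$. Thus $\rho\le1$. Finally, the equation $D^*D\Phi=\frac{m^2}2(1-\rho)\Phi$ gives (2.2). **QED**

## 3. Study of the functional on a sphere

For a state on an oriented surface, $Y$ and $W$ denote the normal components of the fields, and $D$ is the tangential derivative. We put $\rho=|\Phi|^2$ and
$$u_b=|W|^2+\gamma(Y-b)^2+4|D\Phi|^2+m^2(1-\rho)^2 .$$
If $\langle Y\rangle=b$, then $\langle u_b\rangle=\langle u_0\rangle-\gamma b^2$.

The restriction of a monopole to $S_r$ has $\langle Y\rangle_r=b=\nu/r^2$. Dropping the tangential components of the magnetic fields gives
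$$g(r)+\frac{\epsilon_n}{4r^4}\ \ge\ \langle u_b\rangle_r+4\langle|D_r\Phi|^2\rangle_r,\tag{3.1}$$
where $D_r$ is the radial derivative.

### 3.1 The Bochner–Kodaira–Nakano formula

Consider a smooth state on a sphere, or on a rectangle with $\Phi$ supported in the interior. Since $[D_1,D_2]=-i\mathcal B$, integration by parts gives
$$\int|D\Phi|^2=\int|(D_1+iD_2)\Phi|^2+\int\Phi^\dagger\mathcal B\,\Phi .\tag{3.2}$$
The eigenvalues of $\mathcal B$ are $\frac12(Y\pm|W|)$. Therefore
$$2\langle|D\Phi|^2\rangle\ge\langle(Y-|W|)\rho\rangle .\tag{3.3}$$

At $m=z$ this formula yields the Bogomol'nyi decomposition of Ambjørn and Olesen [AO2]. For other couplings we separate a self-dual part and keep track of the remainder, as is done for the Abelian model in [Du].

For $\mu\ge z$ and $b\ge0$, define $e_\mu(b)$ and $\rho_\mu(b)$ by:

| | $b\le m/\mu$ | $m/\mu\le b\le m\mu$ | $b\ge m\mu$ |
|---|---|---|---|
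| $e_\mu(b)$ | $b^2$ | $m^2-\dfrac{(m\mu-b)^2}{\mu^2-1}$ | $m^2$ |
| $\rho_\mu(b)$ | $1$ | $\dfrac{m\mu-b}{m\mu-m/\mu}$ | $0$ |

The function $e_\mu$ is $C^1$. Two integrations by parts give
$$4\pi\int_0^\infty e_\mu(s^{-2})\,s^2ds=2\pi\int_0^\infty e_\mu(b)\,b^{-5/2}db=\frac{8\pi}3\int_0^\infty e_\mu''(b)\,b^{-1/2}db=C(\mu).\tag{3.4}$$

**Lemma 3.1.** *Let $Y,\omega,q$ be square integrable functions with $q\ge0$ and $\langle Y\rangle=b\ge0$. Let $\mu\ge z$ and $t=\min(b,m/\mu)$. Then*
$$\big\langle\omega^2+\gamma(Y-b)^2+2t(Y-\omega)q+m^2(1-q)^2\big\rangle\ \ge\ e_\mu(b)+(m^2-t^2)\big(\langle q\rangle-\rho_\mu(b)\big)^2 .$$

*Proof.* Write $\bar q=\langle q\rangle$. We have $\langle Yq\rangle=b\bar q+\langle(Y-b)(q-\bar q)\rangle$ and $1+1/\gamma=z^2$. The left side therefore equals
$$\langle(\omega-tq)^2\rangle+\gamma\Big\langle\big(Y-b+\tfrac t\gamma(q-\bar q)\big)^2\Big\rangle+(m^2-t^2z^2)\langle(q-\bar q)^2\rangle+h(\bar q),$$
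where $h(\bar q)=2tb\bar q-t^2\bar q^2+m^2(1-\bar q)^2$. The first three terms are nonnegative because $tz\le m$.

If $b\le m/\mu$, then $t=b$ and $h=b^2+(m^2-t^2)(1-\bar q)^2$.

Otherwise $t=m/\mu$, so $m^2-t^2=t^2(\mu^2-1)$ and
$$h=m^2+2t(b-m\mu)\bar q+(m^2-t^2)\bar q^2 .$$
For $b\le m\mu$ we complete the square. For $b\ge m\mu$ we drop the linear term. **QED**

**Theorem 3.2.** *In the setting of (3.2), let $\langle Y\rangle=b\ge0$, $\mu\ge z$ and $t=\min(b,m/\mu)$. Then*
$$\langle u_b\rangle\ \ge\ e_\mu(b)+4(1-t)\langle|D\Phi|^2\rangle+(m^2-t^2)\big(\langle\rho\rangle-\rho_\mu(b)\big)^2 .\tag{3.5}$$

*Proof.* Write $4|D\Phi|^2=4t|D\Phi|^2+4(1-t)|D\Phi|^2$. Apply (3.3) to the first term, and then Lemma 3.1 with $\omega=|W|$ and $q=\rho$. **QED**

**Remark 3.3.** For $\mu=\max(m,z)$ we have $t\le1$, so both remainders in (3.5) are nonnegative. By (3.1) and (3.4), $\mathcal E_n\ge C(\max(m,z))\,\nu^{3/2}$ for every even $n$.

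### 3.2 Symmetries of minimizing states

**Proposition 3.4.** *For $n\ge2$, the connection of a minimizer is irreducible.*

*Proof.* Suppose that $E=E_1\oplus E_2$ is a parallel orthogonal splitting. Let $d_j$ be the degree of $E_j$, $B_j$ its normal magnetic field, and $\rho_j$ the squared norm of the corresponding component of $\Phi$.

We have $\langle|W|^2\rangle_r\ge\langle B_1-B_2\rangle_r^2=(d_1-d_2)^2/(4r^4)$. Finiteness of the energy near the origin forces $|d_1-d_2|=\epsilon_n$. Hence $d_1,d_2\ge1$.

The function
$$J(r)=\int_{S_r}B_1^2+B_2^2+|D\Phi|^2+(1-\rho)^2$$
is integrable at infinity, so $rJ(r)\to0$ along a sequence $r\to\infty$. Formula (3.2) on $E_j$ gives $\int_{S_r}B_j\rho_j\le J(r)$. Since $|\nabla\rho_j|\le2|D\Phi|$, the Poincaré inequality on $S_r$ gives
$$2\pi d_j\langle\rho_j\rangle_r=\int_{S_r}B_j\rho_j+\int_{S_r}B_j\big(\langle\rho_j\rangle_r-\rho_j\big)\le(1+Cr)J(r).$$
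Along the sequence, both $\langle\rho\rangle_r$ and $\langle(1-\rho)^2\rangle_r$ tend to zero. This is impossible. **QED**

For a smooth state, let $\widehat G$ be the group of unitary automorphisms of $E$ that cover a rotation and preserve $A$ and $\Phi$. Give the unitary frame bundle the metric determined by $A$. Then $\widehat G$ is a closed group of isometries, and it preserves the compact part lying over $S_1$. By the Myers–Steenrod theorem it is a compact Lie group. Its image $G\subset SO(3)$ is the group of rotations that preserve the state up to gauge.

The state is *spherically symmetric* if $G=SO(3)$, and *axially symmetric* if $G$ contains a circle. If it is not axially symmetric, then $G$ is finite.

*Proof of Theorem 1.1.* Only the last assertion remains. Suppose $n\ge3$ and $G=SO(3)$. The surjection from the Lie algebra of $\widehat G$ onto $\mathfrak{so}(3)$ splits. Thus $SU(2)$ acts on $E$, lifting the rotations and preserving the state.

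The stabilizer of a point $x$ is a circle. It acts on $E_x$ with two integer weights, independent of $x$, whose sum is $n$ for a suitable orientation. Since $\Phi\not\equiv0$, these weights are $0$ and $n$.

The second fundamental form of the line bundle of weight $0$ is invariant under the circle. At $x$ it belongs to a representation with weights $n$ and $n\pm2$, none of which is zero. It therefore vanishes, contrary to Proposition 3.4. **QED**

### 3.3 Axially symmetric states

When $m>z$, Theorem 3.2 gives the lower bound $e_m$. Axial symmetry improves it to $e_z$, up to a small error.

**Theorem 3.5.** *A smooth axially symmetric state satisfies, for every $r>0$ and $b=\nu/r^2$,*
$$\langle u_b\rangle_r\ge e_z(b)-\frac{4\sqrt2\,m^2}{z\,r}.$$

*Proof.*

**Step 1.** Let $X=\partial_\varphi$ generate the symmetry. Its lift to $\widehat G$ acts on sections as $D_X+i\Xi$, with $\Xi$ Hermitian. Invariance of the state means (compare [FM])
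$$D_X\Phi=-i\Xi\Phi,\qquad iD\Xi=F_A(X,\cdot).$$
Write $\Xi=\frac12(\xi+\zeta\cdot\sigma)$. On $S_r$ let $\varrho=|X|=r\sin\theta$, and let a prime denote the arclength derivative along a meridian. For a suitable orientation of the meridian,
$$\xi'=\varrho Y,\qquad\big||\zeta|'\big|\le\varrho|W|,\qquad 4|D\Phi|^2\ge\frac{(|\xi|-|\zeta|)^2}{r^2}\,\rho .\tag{3.6}$$

**Step 2.** Put $K=\sqrt2\,m$ and $w=\max(|\zeta|,Kr)$, and let
$$Z=\{|\xi-w|\le Kr\}\cup\{|\xi+w|\le Kr\}.$$
Outside $Z$ we have $\big||\xi|-|\zeta|\big|>Kr$. This is immediate if $w=|\zeta|$. If $w=Kr$, it follows from $|\xi|>2Kr$. By (3.6),
$$4|D\Phi|^2+m^2(1-\rho)^2\ge2m^2\rho+m^2(1-\rho)^2\ge m^2\quad\text{outside }Z.\tag{3.7}$$

**Step 3.** Let $T$ be truncation to $[-Kr,Kr]$, and let $\Theta=-T(\xi+w)-T(\xi-w)$. By (3.6),
$$-(\xi\pm w)'\le\varrho(|W|-Y).$$
The two sets defining $Z$ meet only where $\xi=0$ and $w=Kr$. On that intersection $\xi'$, $w'$ and $Y$ vanish almost everywhere. Hence
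$$\Theta'\le\varrho\,(|W|-Y)\,\mathbf 1_Z\quad\text{almost everywhere.}$$
The area element is $2\pi\varrho$ times arclength, and $|\Theta|\le2Kr$. Integrating gives
$$\langle(Y-|W|)\mathbf 1_Z\rangle_r\le2K/r.\tag{3.8}$$

**Step 4.** Let $t=\min(b,m/z)$. By (3.7) and (3.8),
$$\langle u_b\rangle_r+\frac{4tK}r\ge\big\langle|W|^2+\gamma(Y-b)^2+2t(Y-|W|)\mathbf 1_Z+m^2(1-\mathbf 1_Z)^2\big\rangle_r .$$
Apply Lemma 3.1 with $q=\mathbf 1_Z$ and $\mu=z$. **QED**

## 4. The reduced problem

### 4.1 Cells

**Definition 4.1.** A *cell* is a state $(y,a,\Phi)$ on a rectangle $Q\subset\mathbb R^2$ such that $y,\Phi\in H^1$, $a\in L^4$, $\operatorname{curl}a\in L^2$, and $a,\Phi$ have compact support in the interior of $Q$. For $b\in\mathbb R$ we set
$$e(b)=\inf\big\{\langle u_b\rangle_Q:\ \text{cells with }\langle Y\rangle_Q=b\big\},\qquad f(b)=e(b)+\gamma b^2 .$$
The rectangle is allowed to vary.

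The cell $a=\Phi=0$, $Y=b$ shows that $0\le e\le m^2$. Let $y_b=\frac b2(-x_2,x_1)$.

**Lemma 4.2.** *The infimum $e(b)$ is unchanged if we require $y=y_b+\eta$ with $\eta,a,\Phi$ smooth and supported in the interior of $Q$. The function $f$ is convex, so $e$ is continuous.*

*Proof.* The energy of a cell is continuous in the norms of Definition 4.1. Approximate $Y-b$ in $L^2$ by smooth compactly supported functions of mean zero. The potentials can be chosen to converge to $y$ in $H^1$. Each approximation is the curl of a smooth compactly supported $\eta$, so an $H^2$ change of gauge brings its potential to $y_b+\eta$. Mollifying $a$ and $\Phi$ proves the first assertion.

Cells can be placed side by side. To do so, define $Y$ piecewise and choose an $H^1$ potential for it on the large rectangle. On each cell this potential differs from the original one by the gradient of an $H^2$ function, which we absorb in the phase of $\Phi$.

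Now take cells with mean fields $b_1$ and $b_2$. Divide a large square into two rectangles of area fractions $\lambda$ and $1-\lambda$. Fill the $j$-th rectangle with copies of the $j$-th cell, and put $a=\Phi=0$, $Y=b_j$ on the strips left over. The mean field is exactly $\lambda b_1+(1-\lambda)b_2$. Letting the square grow proves convexity. **QED**

### 4.2 Removal of the boundary conditions

**Lemma 4.3.** *Let $\Lambda$ be an affine function with $\Lambda\le f$. Every smooth state on $Q=[0,\ell]^2$, with $\ell\ge2$ and $|\Phi|\le1$, satisfies*
$$\int_Q\Lambda(Y)\le(1+\ell^{-1/2})\int_Qu_0+C\ell^{3/2},$$
*where $C$ depends only on $m$ and $\Lambda$.*

*Proof.* We turn the state into a cell on $Q'=[-1,\ell+3]\times[-1,\ell+1]$.

**Step 1.** Choose an $SU(2)$ gauge in which $a_1=0$ on $Q$ and $a_2=0$ on the left side. The tangential component of $a$ then vanishes on three sides.

On the right side, the connection $a_2(\ell,x_2)dx_2$ has the same holonomy as a constant connection $(c/\ell)dx_2$ with $|c|\le2\pi$. The two are related by a gauge transformation $h:[0,\ell]\to SU(2)$ with $h(0)=h(\ell)=1$. Since $SU(2)$ is simply connected, there is a smooth map $\tilde h$ on $[\ell,\ell+1]\times[0,\ell]$ equal to $h$ on the right side and to $1$ on the other three sides.

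On this strip, let $a$ be the transform by $\tilde h$ of the flat connection $a_2(\ell,x_2)dx_2$. On $[\ell+1,\ell+2]\times[0,\ell]$, put
$$a=(\ell+2-x_1)\,(c/\ell)\,dx_2.$$
Elsewhere put $a=0$. The form $a$ is bounded and its tangential components match across all interfaces, so $\operatorname{curl}a\in L^2$. The extension adds at most $4\pi^2/\ell$ to $\int|W|^2$.

**Step 2.** Extend $Y$ by zero. Replace $\Phi$ by $\chi\Phi$, where $0\leq\chi\leq1$ is supported in the interior of $Q$, equals $1$ at distance at least $1$ from $\partial Q$, and has bounded gradient. We have
$$|D(\chi\Phi)|^2\le(1+\ell^{-1/2})|D\Phi|^2+(1+\ell^{1/2})|\nabla\chi|^2 .$$
The potential term changes only on a set of area $O(\ell)$. The total energy of the resulting cell is thus at most $(1+\ell^{-1/2})\int_Qu_0+C\ell^{3/2}$.

By the definition of $f$, this energy is at least $\int_{Q'}\Lambda(Y)=\int_Q\Lambda(Y)+O(\ell)$. **QED**

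### 4.3 Evaluation of the reduced energy

**Theorem 4.4.** *For $b\ge0$,*
$$e_{\max(m,z)}(b)\le e(b)\le e_z(b).$$
*If $m\le z$, then $e=e_z$. If $m>z$, then $e=e_m=e_z$ outside $(1,m^2)$, and $e<e_z$ on $(1,m^2)$.*

*Proof.*

**Step 1.** The lower bound follows from Lemma 4.2 and Theorem 3.2.

Consider the vacuum $D=\nabla-i\operatorname{diag}(0,y_b)$, $\Phi=(1,0)$. It has $Y=b$ and $u_b=b^2$. Apply Lemma 4.3 with $\Lambda$ a supporting line of $f$ at $b$, and let $\ell\to\infty$. This gives $e(b)\le b^2$.

We also know that $e\le m^2$. Hence $e\le e_z$ outside $(m/z,mz)$. On that interval $e_z(b)+\gamma b^2$ is affine, so convexity of $f$ gives $e\le e_z$ there too. The stated equalities follow.

**Step 2.** *We have $e(b)<m^2$ for $0<b<m^2$.*

Take the cell $y=y_b$, $a=0$, $\Phi=(\psi,0)$. Then
$$\int(u_b-m^2)=\int4|D\psi|^2-2m^2|\psi|^2+m^2|\psi|^4 .$$
The Gaussian $e^{-b|x|^2/8}$ satisfies $\int|D\psi|^2=\frac b2\int|\psi|^2$. The integral is therefore negative for a small multiple of this Gaussian, cut off at a large radius.

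**Step 3.** *We have $e(b)<b^2$ for $b>1$.*

We use the unstable mode of [NO, AO1]. Keep $\Phi=(1,0)$ and take
$$D_j=\partial_j-i\begin{pmatrix}0&\bar w_j\\ w_j&(y_b)_j\end{pmatrix},\qquad (w_1,w_2)=(\psi,i\psi).$$
Write $\nabla^b=\nabla-iy_b$. The entries of the magnetic field are
$$\mathcal B_{11}=2|\psi|^2,\qquad \mathcal B_{22}=b-2|\psi|^2,\qquad \mathcal B_{21}=i(\nabla^b_1+i\nabla^b_2)\psi .$$
Thus $Y=b$ and
$$u_b=b^2+4|(\nabla^b_1+i\nabla^b_2)\psi|^2-8(b-1)|\psi|^2+16|\psi|^4 .$$
The derivative term vanishes for $e^{-b|x|^2/4}$. A small multiple of this function, cut off at a large radius, gives $\int(u_b-b^2)<0$.

Repeat this perturbation periodically with disjoint supports, using magnetic translations. Lemma 4.3, applied as in Step 1, gives $e(b)<b^2$.

**Step 4.** Suppose $m>z$. Steps 2 and 3 give $e<e_z$ on $[mz,m^2)$ and on $(1,m/z]$. The convex function $f$ is thus strictly below the affine function $e_z+\gamma b^2$ at both ends of $[m/z,mz]$, and hence on the whole interval. **QED**

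## 5. Asymptotic analysis of the minimum $\mathcal E_n$

### 5.1 The energy

We set
$$C_*=4\pi\int_0^\infty e(s^{-2})\,s^2ds .$$
This is finite by Theorem 4.4.

We use the following charts. For each $\delta>0$ there are finitely many disjoint closed sets $\Omega_j\subset S^2$ that cover all but a fraction $\delta$ of its area, and diffeomorphisms $\kappa_j$ from $\Omega_j$ onto squares. The $\kappa_j$ preserve area and orientation, and their differentials distort lengths by a factor at most $1+\delta$. To obtain them, divide the sphere into small pieces and take a fine grid in Lambert's equal-area chart on each piece.

**Proposition 5.1.** *Fix $b$. Smooth states on spheres $S_r$, $r\to\infty$, with $\langle Y\rangle_r=b$ and $|\Phi|\le1$ satisfy $\liminf\langle u_b\rangle_r\ge e(b)$.*

*Proof.* Let $\Lambda$ be a supporting line of $f$ at $b$. Transport the state from $r\Omega_j$ to the square $r\kappa_j(\Omega_j)$, and apply Lemma 4.3. On the rest of the sphere use
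$$\Lambda(Y)\le f(Y)\le\gamma Y^2+m^2\le u_0+m^2 .$$
Summing gives
$$f(b)=\langle\Lambda(Y)\rangle_r\le(1+o(1))(1+\delta)^2\langle u_0\rangle_r+m^2\delta+o(1).$$
Let $r\to\infty$ and then $\delta\to0$. **QED**

**Proposition 5.2.** *We have $\limsup\nu^{-3/2}\mathcal E_n\le C_*$.*

*Proof.*

**Step 1.** Fix $0<s_-<1<s_+$ and $0<\delta<1$. Choose a subdivision $s_-=s_0<\dots<s_k=s_+$ with $s_{i+1}\le(1+\delta)s_i$. Put $b_i=s_i^{-2}$ and $R_i=s_i\sqrt\nu$. By continuity we may assume that $e(b_i)\le e(s^{-2})+\delta$ on $[s_i,s_{i+1}]$.

For each $i$ choose a smooth cell as in Lemma 4.2, with $\langle u_{b_i}\rangle\le e(b_i)+\delta$. These choices do not depend on $n$.

Fill the square $R_i\kappa_j(\Omega_j)$ with magnetic translates of this cell, leaving strips of bounded width. We obtain a compactly supported perturbation $(\eta,a,\Phi)$ of the state $(y_{b_i},0,0)$. The quantities $\eta$, $a$, $\Phi$, $\operatorname{curl}\eta$, $\operatorname{curl}a$ and $D\Phi$ are bounded independently of $n$.

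**Step 2.** Start from the state of Proposition 2.2 with $R=s_+\sqrt\nu$. On the box
$$\{x:\ x/|x|\in\Omega_j,\ R_i\le|x|\le R_{i+1}\}$$
consider the map $p(x)=R_i\kappa_j(x/|x|)$. Its differential has norm at most $1+\delta$.

The pull-back of $b_i\,dx_1\wedge dx_2$ is $\nu$ times the area form of $S^2$, which is the two-form associated with $Y_0$. For even $n$, in a suitable gauge on the box, $A_S$ is therefore the pull-back of $\nabla-\frac i2y_{b_i}$. For odd $n$, it differs from this pull-back by an $\mathfrak{su}(2)$-valued form which is $O(\nu^{-1/2})$, together with its derivative.

Add the pull-back of $(\eta,a,\Phi)$ on each box, multiplied by a radial cutoff. The cutoff vanishes near $R_i$ and $R_{i+1}$, and equals $1$ at distance at least $1$ from them. This gives a smooth state of charge $n$.

**Step 3.** The cutoff layers and the junction have total volume $O(\nu)$ and bounded energy density. At all other radii in $[R_i,R_{i+1}]$,
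$$g(r)\le(1+\delta)^4\big(e(b_i)+\delta\big)+m^2\delta+o(1).$$
For $r<R_0$ we have $g=m^2$, and for $r>R+1$ we have $g\le\nu^2/r^4$. Hence
$$\limsup\nu^{-3/2}\mathcal E_n\le\frac{4\pi}3m^2s_-^3+4\pi\int_{s_-}^{s_+}\big(e(s^{-2})+C\delta\big)s^2ds+\frac{4\pi}{s_+}.$$
Let $\delta\to0$, and then $s_-\to0$ and $s_+\to\infty$. **QED**

For a minimizer of charge $n$, put $G_n(s)=g(s\sqrt\nu)$ and $U_n(s)=\langle u_{s^{-2}}\rangle_{s\sqrt\nu}$. Then
$$\nu^{-3/2}\mathcal E_n=4\pi\int_0^\infty G_n(s)\,s^2ds.$$

*Proof of Theorem 1.2.* By (3.1) and Proposition 5.1, for each $s>0$,
$$\liminf G_n(s)\ge\liminf U_n(s)\ge e(s^{-2}).\tag{5.1}$$
Since $G_n\ge0$, Fatou's lemma and Proposition 5.2 give $\nu^{-3/2}\mathcal E_n\to C_*$. The assertions about $C_*$ follow from Theorem 4.4 and (3.4). **QED**

*Proof of Theorem 1.3.* For axially symmetric states, (3.1) and Theorem 3.5 give $\liminf g(s\sqrt\nu)\ge e_z(s^{-2})$ for every $s$. Fatou's lemma and (3.4) give the lower bound $C(z)$.

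If $m>z$, then $C_*<C(z)$. For large $n$ no minimizer is axially symmetric, so its group $G$ is finite. **QED**

### 5.2 The phase diagram

**Lemma 5.3.** *For minimizers, $U_n\to e(s^{-2})$ and $\langle|D_r\Phi_n|^2\rangle_{s\sqrt\nu}\to0$ in $L^1_{loc}(0,\infty)$.*

*Proof.* By (5.1) and dominated convergence, $(e(s^{-2})-G_n)_+$ and $(e(s^{-2})-U_n)_+$ tend to zero in $L^1(s^2ds)$. The integrals of $G_n$ converge to that of $e(s^{-2})$, so $G_n\to e(s^{-2})$ in $L^1(s^2ds)$.

By (3.1), uniformly on compact sets,
$$U_n+4\langle|D_r\Phi_n|^2\rangle_{s\sqrt\nu}\le G_n+o(1).$$
Both assertions follow. **QED**

*Proof of Theorem 1.4.*

**Step 1.** Take $\mu=\max(m,z)$ in (3.5). Since $t\le m/\mu\le1$,
$$m^2(1-\mu^{-2})\big(P_n(s)-\rho_\mu(s^{-2})\big)^2\le U_n(s)-e_\mu(s^{-2}).$$
By Lemma 5.3, $P_n\to\rho_\mu(s^{-2})$ on every interval where $e(s^{-2})=e_\mu(s^{-2})$. By Theorem 4.4, this equality holds everywhere if $m\le z$, and outside $(1/m,1)$ if $m>z$. This proves all the assertions about $P_n$.

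**Step 2.** Put $K_n(s)=\langle|D\Phi_n|^2\rangle_{s\sqrt\nu}$, with the full three-dimensional derivative. Let $\chi\in C_c^\infty(0,\infty)$ be nonnegative. Multiply (2.2) by $\chi(|x|/\sqrt\nu)$ and integrate by parts. Since $0\le\rho\le1$,
$$\int_0^\infty\chi\,(2K_n-m^2N_n)\,s^2ds=O(1/\nu).\tag{5.2}$$

**Step 3.** Suppose $m<z$. In (3.5) with $\mu=z$ we have $1-t\ge1-m/z>0$, and $e=e_z$. Together with Lemma 5.3, this gives $K_n\to0$ in $L^1_{loc}$. Since $N_n\geq0$, (5.2) gives $N_n\to0$.

**Step 4.** Suppose $m>z$. We again use (3.5) with $\mu=z$. Now $t-1\le m/z-1$, so
$$4\Big(\frac mz-1\Big)K_n(s)\ge e_z(s^{-2})-U_n(s).$$
The right side converges in $L^1_{loc}$ to $(e_z-e)(s^{-2})$. By Theorem 4.4 this limit is positive on $(1/m,1)$. Taking a nonzero $\chi$ supported in $I$ in (5.2) gives $\liminf\int_IN_n>0$. **QED**

### 5.3 Conclusion and references

The spherically symmetric monopole of charge $2$ was found numerically by Cho and Maison [CM]. Its existence was proved by Yang [Ya].

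The article [GV1] establishes the instability of the Dirac monopoles with $n\ge2$. It tests the stability of the Cho–Maison solution numerically in the lowest angular momenta, and it states the conjecture proved here. The article [GV2] constructs axially symmetric solutions of even charge numerically. It leaves their stability open and suggests that solutions without continuous symmetry should exist. We know of no earlier existence proof for non-Abelian electroweak monopoles with $n\ge3$.

The Bogomol'nyi method [Bo] was applied to the planar electroweak theory by Ambjørn and Olesen [AO1, AO2], to whom the picture of a condensate between the broken and symmetric phases is due. Periodic solutions are constructed in [SY] at $M_H=M_Z$, and in [GS] near the first critical field. In the Abelian model, [Du] uses the Bochner–Kodaira–Nakano formula away from the self-dual coupling to determine critical fields exactly. A bulk energy defined by a cell problem, comparable to our function $e$, appears in [SS].

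A round corona between the radii $\sqrt{n/2}/M_H$ and $\sqrt{n/2}/M_W$ was predicted by Maldacena [Ma] for magnetic black holes, by comparison with the planar theory. The order $n^{3/2}$ for the energy is the one expected from that picture. Theorems 1.2 and 1.4(a) establish it for ground states in flat space.

Our proof does not give an explicit charge beyond which axial symmetry is broken. Nor does it determine the microscopic pattern in the corona, on which the exact value of $C_*$ depends when $M_H>M_Z$.
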